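\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\overline B}

\title{Roads in Liouville quantum gravity\\ and the derivative of its dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hausdorff dimension $d_\gamma$ of Liouville quantum gravity is a continuously differentiable function of $\gamma\in(0,2)$. Its derivative can be read off any path of finite length: almost surely, the length measure of every such path has Euclidean dimension $(4-\gamma^2)/(2d_\gamma-2\gamma d_\gamma')$. We deduce both facts from an ergodic theorem for the field around typical points of finite-length paths. In particular, geodesics have a deterministic typical thickness. We also show that, unlike in the directed landscape, a path of almost minimal length can spend none of its length on geodesics. The main tool is a zero-one law for additive functionals of geodesics.
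\end{abstract}

\tableofcontents

\section{Introduction}

Around almost every one of its points, a finite-length path in Liouville quantum gravity (LQG) sees the same field statistics as a geodesic. Yet it may have no length in common with any geodesic. We prove both statements, and we use the first to differentiate the dimension of LQG.

Let $h$ be a whole-plane Gaussian free field, and let $h_r(z)$ be its average on the circle of radius $r$ about $z$. For $\gamma\in(0,2)$, let $D$ be the $\gamma$-LQG metric \cite{DDDF,GM1}, and let $d_\gamma$ be the Hausdorff dimension of $(\mathbb C,D)$ \cite{DG,GP2}. The metric has formal length element $e^{\xi h}|dz|$ and coordinate change parameter $Q$, where
\[
\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2 .
\]
Following Agarwal, Sarkar and Vir\'ag \cite{ASV}, we use the word {\bf road} for a path $\pi$ whose length $|\pi|$ is finite. Its {\bf length measure} $\mu_\pi$ gives each set the $D$-length that $\pi$ spends there.

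\begin{theorem}\label{t:main}
The function $\gamma\mapsto d_\gamma$ is continuously differentiable on $(0,2)$, and $d_\gamma>\gamma d'_\gamma$. Set
\[
\kappa_\gamma=\frac{4-\gamma^2}{2(d_\gamma-\gamma d_\gamma')},\qquad \alpha_\gamma=Q-\frac{\kappa_\gamma}{\xi}.
\]
For each $\gamma$, almost surely, every road $\pi$ satisfies
\[
\lim_{r\to0}\frac{h_r(z)}{\log(1/r)}=\alpha_\gamma\qquad\text{for $\mu_\pi$-almost every }z.
\]
\end{theorem}

This limit is called the {\bf thickness} of $z$. The formula for it can also be written as $\alpha_\gamma=d(\xi Q)/d\xi$. The number $\kappa_\gamma$ is itself a dimension.

\begin{corollary}\label{c:dim}
Almost surely, for every road $\pi$ and $\mu_\pi$-almost every $z$, the Euclidean balls about $z$ satisfy $\mu_\pi(B_r(z))=r^{\kappa_\gamma+o(1)}$ as $r\to0$.
\end{corollary}

In the directed landscape, roads resemble geodesics for a simple reason: by the main theorem of \cite{ASV}, they run along geodesics at almost all times. That theorem is false in LQG. Write $\cG$ for the set of points that are interior to some geodesic.

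\begin{theorem}\label{t:avoid}
Almost surely, for all $x\ne y$ and $\eps>0$ there is a road $\pi$ from $x$ to $y$ with $|\pi|\le D(x,y)+\eps$ and $\mu_\pi(\cG)=0$.
\end{theorem}

Here is a heuristic for the difference. At any one scale, a fraction $\delta$ of a geodesic can be rerouted at relative cost $\delta$. In LQG the total cost is $\delta^2$, whatever the scale. Fractions with $\sum\delta_j=\infty$ and $\sum\delta_j^2<\infty$ then move almost every point infinitely often. In the landscape, the same operation at time scale $r$ costs $\delta^2r^{-2/3}$.

\subsection{An ergodic theorem and the proof of the main theorem}

For an open annulus $A$ centered at $0$ and a distribution $g$, put
\[
\|g\|_{A,m}=\sup\Big\{(g,\psi):\psi\in C_c^\infty(A),\ \textstyle\int\psi=0,\ \|\psi\|_{C^m}\le1\Big\}.
\]
Annuli always have positive and finite radii. An {\bf observable} is a bounded function of a distribution that is Lipschitz for some seminorm $\|\cdot\|_{A,2}$. Observables ignore additive constants.

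\begin{theorem}[Ergodic theorem on roads]\label{t:ergodic}
For every observable $\Phi$ there is a continuous function $\gamma\mapsto m_\gamma(\Phi)$ with the following property. For each $\gamma$, almost surely, for every road $\pi$ and $\mu_\pi$-almost every $z$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\Phi\big(h(z+e^{-t}\,\cdot)\big)\,dt=m_\gamma(\Phi).
\]
\end{theorem}

The proof has three steps. First, if a geodesic displays some local picture with positive probability, then small copies of that picture occupy a positive fraction of its length at many scales (Proposition \ref{p:recur}). Second, a Lipschitz function cannot be far from linear on that many intervals. So every local, scale invariant, additive functional of geodesics that is bounded by length is a constant multiple of length (Theorem \ref{t:zeroone}). Third, a road is close to a geodesic at small scales, and a martingale argument turns averages over arcs into averages over scales (Proposition \ref{p:average}).

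For Theorem \ref{t:main}, we measure a $\gamma$-geodesic with the metric of a nearby parameter. This shows that the typical thickness is a supergradient of $\xi\mapsto\xi Q$. Continuity of the thickness then gives the derivative. For Theorem \ref{t:avoid}, we apply the second step to the cost of avoiding a geodesic.

\subsection{Related work}

Ding and Gwynne \cite{DG} proved that $d_\gamma$ is continuous and increasing. Gwynne and Pfeffer \cite{GP1} bounded difference quotients of the distance exponent, and the Euclidean dimension of geodesics, by evaluating one path at two values of $\xi$. We use the same comparison and make it exact to first order. The link between derivatives of a time constant and averages along geodesics is classical in first passage percolation; see \cite{Bates}. We do not determine the value of $d_\gamma$, and we do not treat the critical or supercritical metrics.

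Thickness along geodesics is the subject of \cite[Problem 5.3]{DDG}. The closest earlier work is by Bhatia and Kavvadias \cite{BK2}, who prove that extremal behavior is uniform along geodesics. They point out that their method gives no information on average thickness, because the arcs it controls may carry a vanishing fraction of the length. Proposition \ref{p:recur} supplies a positive fraction. Basu, Bhatia and Ganguly \cite{BBG} average the environment along an infinite LQG geodesic at scales comparable to the distance from its start. Environments seen from geodesics are studied for random maps in \cite{Die}, and in the KPZ class in \cite{DSV,MSZ}.

We borrow several tools. Steering a geodesic by subtracting a bump function is an idea of Gwynne and Miller \cite{GM1}, and Ding and Gwynne \cite{DG2} combine it with counting. We rely on the strong confluence theorem of \cite{BK1}, first proved for the Brownian map in \cite{MQ2}. Section \ref{s:uniform} adapts the conformal crossing argument and variance bootstrap of \cite{DDDF} and the covering argument of \cite{GM4}. To our knowledge, continuity of the metric in $\gamma$ has also been obtained by Kavvadias. We prove the estimates we need, and claim no novelty for that section. The study of all roads at once through cheap detours comes from \cite{ASV}.

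\subsection{Organization of the paper}

Known results are in Section \ref{s:prelim}, and Section \ref{s:uniform} compares metrics with different parameters. The three steps above occupy Sections \ref{s:recur}, \ref{s:zeroone} and \ref{s:average}. In Section \ref{s:main} we prove Theorems \ref{t:ergodic} and \ref{t:main} and Corollary \ref{c:dim}, and then build the roads of Theorem \ref{t:avoid}.

\section{Notation and preliminaries}\label{s:prelim}

Balls, neighborhoods and diameters are Euclidean, and $B_r=B_r(0)$. We normalize $h_1(0)=0$. The constants $c,C>0$ may vary between occurrences, and $J$ denotes a compact subinterval of $(0,2)$. Some events involve quantifiers over paths or metrics. They are universally measurable, and we complete the probability space.

\subsection{The metric}

We scale $D=D_h$ by a deterministic factor so that $D(\partial B_1,\partial B_2)$ has median $1$. The following facts are from \cite{DFGPS,GM1,GM3}.
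\begin{itemize}
\item $D$ is a proper geodesic metric, locally bi-H\"older with respect to the Euclidean metric. The variable $\log D(\partial B_1,\partial B_2)$ has finite variance.
\item Lengths of paths in an open set $U$ are determined by $h|_U$. For continuous $f$, the metric $D_{h+f}=e^{\xi f}\cdot D_h$ is obtained by multiplying the length element by $e^{\xi f}$.
\item For a fixed conformal map $\varphi$, the length of $\varphi\circ\pi$ in the field $h$ equals the length of $\pi$ in the field $h\circ\varphi+Q\log|\varphi'|$.
\end{itemize}
In particular, $h^{z,r}=h(z+r\,\cdot)-h_r(z)$ has the law of $h$, and
\[
D_h(z+ru,z+rv)=s_r(z)\,D_{h^{z,r}}(u,v),\qquad s_r(z)=r^{\xi Q}e^{\xi h_r(z)}.
\]
The map $\gamma\mapsto\xi$ is continuous and strictly increasing \cite{DG}. We may therefore regard $G=\xi Q$ as a function of $\xi$.

Roads are parametrized by length unless we say otherwise. By Kirchheim's theorem \cite{Kir}, almost every time $t$ of a road satisfies
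\begin{equation}\label{e:kir}
D(\pi(s),\pi(s'))=|s-s'|+o(|s-t|+|s'-t|)\qquad\text{as }s,s'\to t.
\end{equation}

\subsection{Geodesics}

For fixed $x\neq y$, the geodesic $P_{x,y}$ is almost surely unique \cite{MQ1}. Almost surely, any two geodesics from a fixed point share an initial arc \cite{GM2}. We call $P_{x,y}$ {\bf rational} if $x,y\in\mathbb Q^2$. Convergence of geodesics means uniform convergence of their constant speed parametrizations.

\begin{theorem}[Strong confluence, \cite{BK1}]\label{t:sc}
Almost surely, whenever geodesics $\sigma_n$ converge to a geodesic $\sigma$, each closed arc in the interior of $\sigma$ is contained in $\sigma_n$ for all large $n$.
\end{theorem}

\begin{lemma}\label{l:cover}
Almost surely, $\cG$ is contained in the union of the rational geodesics. Moreover, for all $R,\eps>0$ there are finitely many rational geodesics and an integer $n$ with the following property. Each geodesic in $\cB_R$ is, apart from end arcs of total length at most $\eps$, a concatenation of at most $n$ arcs of these rational geodesics.
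\end{lemma}
\begin{proof}
Let $z$ be interior to a geodesic $\sigma$. Some arc of $\sigma$ around $z$ is the only geodesic between its endpoints. Otherwise, rerouting shorter and shorter arcs would contradict Theorem \ref{t:sc}. Rational geodesics whose endpoints approach those of this arc converge to it. They eventually contain a neighborhood of $z$ in $\sigma$. This proves the first claim, and also the second claim for a single $\sigma$. By Theorem \ref{t:sc}, the arcs found for $\sigma$ with $\eps/2$ serve for all geodesics close to $\sigma$. The set of geodesics in $\cB_R$ of length at least $\eps$ is compact.
\end{proof}

\subsection{Free field estimates}

\begin{lemma}[Most scales are good at every point]\label{l:annulus}
For every annulus $A\supset\partial B_1$ and $\eta>0$ there is $\eps>0$ such that the following holds. Let $E$ be an event determined by $h|_A$, with $\PP(E)\ge1-\eps$. Then with probability at least $1-Ce^{-n}$, every $z\in e^{-2n}\mathbb Z^2\cap B_R$ has $h^{z,e^{-j}}\in E$ for all but $\eta n$ of the integers $j\in[1,n]$. Here $C$ depends only on $A,\eta,R$.
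\end{lemma}

This is \cite[Lemma 3.1]{GM4}, applied to residue classes of $j$, followed by a union bound over $z$.

We also use the standard bounds on circle averages; see \cite{HMP}. Fix $R$ and $\eta\in(0,1]$. With probability at least $1-Ce^{-ck}$, for all $t\in[k,(1+\eta)k]$ and all $z,w\in B_R$ with $|z-w|\le10e^{-k}$,
\begin{equation}\label{e:circle}
|h_{e^{-t}}(z)|\le(2+\eta)t,\qquad |h_{e^{-t}}(z)-h_{e^{-k}}(w)|\le10\sqrt\eta\,k .
\end{equation}
Another standard fact, a consequence of the Markov property, is {\bf decoupling}. Take finitely many discs, and restrict $h$ to each of them modulo a constant. As the ratio of their radii to their mutual distances tends to zero, these restrictions become independent in total variation.

\begin{lemma}\label{l:square}
For every annulus $A$ there is a constant $C$ such that, almost surely, for all $z\in\mathbb C$,
\[
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\|h(z+e^{-j}\,\cdot)\|_{A,1}^2\le C.
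\]
\end{lemma}
\begin{proof}
For fixed $z$, the square root of the sum has mean $O(\sqrt n)$. It is $O(1)$-Lipschitz for the Dirichlet norm, by the Poincar\'e inequality on $A$ and the bounded overlap of the annuli $e^{-j}A$. By Gaussian concentration, it exceeds a large multiple of $\sqrt n$ with probability at most $e^{-5n}$. Apply this with a larger annulus to all points of $e^{-2n}\mathbb Z^2\cap B_R$, and use Borel--Cantelli.
\end{proof}

\section{Comparing metrics with different parameters}\label{s:uniform}

Let $Y$ be the infimal length of a simple loop in $B_3\setminus\cB_2$ that surrounds $0$.

\begin{proposition}\label{p:tight}
As $\gamma$ ranges over $J$, the variables $Y$ are tight. So are the variables $1/D(K,K')$, for any fixed disjoint compact sets $K,K'$.
\end{proposition}
\begin{proof}
Let $X=D(\partial B_1,\partial B_2)$ and $V=\operatorname{Var}\log X<\infty$. All constants below are uniform over $J$. We first show that for every $\eps>0$ there are $\eps'$ and $C$ such that, for all $\ell$,
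\begin{equation}\label{e:rsw}
\PP(X\le\ell)\ge1-\eps'\quad\Longrightarrow\quad\PP(Y<C\ell)\ge1-\eps .
\end{equation}
Choose finitely many rectangles in $B_3\setminus\cB_2$ such that any lengthwise crossings of them together contain a loop around $0$. It suffices to cross one given rectangle. Map $B_{2+a}$ conformally onto the infinite strip that extends it, sending $\pm(2+a)$ to the two ends. For small $a$, after a translation along the strip, $\cB_1$ and a short arc $I\subset\partial B_2$ around $2$ land on opposite sides of the rectangle. Cover $\partial B_2$ by $n_0$ rotations of $I$.

On $B_{2+a}$, the field $h$ is a zero-boundary field plus a harmonic function, whose supremum norm on $\cB_2$ is a fixed finite random variable. So with probability at least $1-2\eps'$, the zero-boundary field has a path in $\cB_2$ of length at most $C\ell$ from $\partial B_1$ to one of the $n_0$ arcs. The metric of a zero-boundary field is positively associated \cite[Section 2]{GM2}. Hence one particular arc is reached in this way with probability at least $1-(2\eps')^{1/n_0}$. Rotate this arc to $I$, map to the strip, and add the harmonic part of $h$ there. With high probability this changes lengths by a bounded factor. This proves \eqref{e:rsw}.

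Choose $\eta\in(0,1)$ with $Q>2+2\eta$ on $J$. Take $\eps$ from Lemma \ref{l:annulus} with $\eta/3$ in place of $\eta$. Since $\log X$ has median $0$, Chebyshev's inequality and \eqref{e:rsw} give $\PP(Y<q)\ge1-\eps$ for $q=Ce^{C\sqrt V}$. Now apply Lemma \ref{l:annulus} to the scales in $[k,(1+\eta)k]$, and use \eqref{e:circle}. With probability at least $1-Ce^{-ck}$, every ball of radius $e^{-2k}$ centered in $\cB_2$ is surrounded by a loop of diameter at most $6e^{-k}$ and length at most $qe^{-ck}$.

Let $\nu$ be the length measure of a shortest path from $\partial B_1$ to $\partial B_2$, divided by $X$. The path spends no more length inside such a loop than the length of the loop, since it could follow the loop instead. This remains true if an endpoint is inside, because the loop then meets the corresponding circle. Thus, on the event above, each of the balls has $\nu$-measure at most $qe^{-ck}/X$.

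For smooth $f$, the function $t\mapsto\log X(h+tf)$ is Lipschitz. It is bounded above by $\log X+\log\int e^{\xi tf}d\nu$, with equality at $0$. So its derivative at $0$, when it exists, is $\xi\int f\,d\nu$. The Gaussian Poincar\'e inequality in a smooth orthonormal basis gives
\begin{align*}
V&\le C\,\EE\iint\log\frac{8}{|z-w|}\,\nu(dz)\nu(dw)
\le C+C\,\EE\sum_{k\ge1}\min\{1,qe^{-ck}/X\}\\
&\le C+C\,\EE\log^+(q/X)\le C(1+\sqrt V).
\end{align*}
Hence $V$ is bounded on $J$. So $\log X$ is tight, and $Y$ is tight by \eqref{e:rsw}. Finally, every path from $K$ to $K'$ crosses one of finitely many fixed annuli $B_{2r}(z)\setminus B_r(z)$.
\end{proof}

Call a scale $j$ {\bf $C_0$-regular} at $z$ if, with $r=e^{-j}$,
\begin{itemize}
\item $D(\partial B_{r/8}(z),\partial B_{r/4}(z))\ge s_r(z)/C_0$, and
\item some simple loop around $z$ in $B_{3r}(z)\setminus\cB_{2r}(z)$ has length at most $C_0s_r(z)$.
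\end{itemize}
By Proposition \ref{p:tight}, this has probability close to $1$ for large $C_0$, uniformly on $J$.

Objects for a second parameter $\tilde\gamma$ carry a tilde. Both metrics use the same field. Put $\delta=\tilde\xi-\xi$ and $\Delta=G(\tilde\xi)-G(\xi)$.

\begin{lemma}\label{l:compare}
Let $\eta\in(0,1]$. There is $C_\eta$ such that for each $R$ the following holds with probability at least $1-Ce^{-ck}$, uniformly over $\gamma,\tilde\gamma\in J$. For every $D$-road $\pi$ in $B_R$ there are points $z,w$, within $10e^{-k}$ of its two endpoints, with
\[
\tilde D(z,w)\le C_\eta\,e^{(10\sqrt\eta|\delta|+\eta|\Delta|)k}\int e^{\delta h_{e^{-k}}(u)-\Delta k}\,\mu_\pi(du).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{l:annulus}, for some $C_0=C_0(\eta,J)$, every point of its grid has a scale $j\in[k,(1+\eta)k]$ that is $C_0$-regular for both metrics. Take the grid point $z_0$ nearest to the start of $\pi$, and its radius $r=e^{-j}$. Follow $\pi$ until it exits $B_r(z_0)$, and repeat from the exit point. Discard the final incomplete piece. If there is no complete piece, take $z=w=\pi(0)$.

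Each piece has $D$-length at least $s_r(z_0)/C_0$, and is enclosed by a loop of $\tilde D$-length at most $C_0\tilde s_r(z_0)$. Since $\tilde s_r(z_0)/s_r(z_0)=e^{\delta h_r(z_0)-\Delta j}$, the estimate \eqref{e:circle} bounds the total $\tilde D$-length of the loops by the right side above. Keep the loops whose interiors are maximal under inclusion. Their interiors have connected union, and two of these loops meet whenever their interiors do. So the loops have connected union. Take $z$ and $w$ on loops enclosing the first and last pieces.
\end{proof}

\begin{corollary}\label{c:compare}
The function $G$ is $3$-Lipschitz. Moreover, for each $\gamma$ there are a constant $L$ and random variables $\omega(\tilde\gamma)$, tending to $0$ in probability as $\tilde\gamma\to\gamma$, with the following property. Every $\tilde D$-geodesic $\sigma\subset\cB_2$, parametrized by $\tilde D$-length, satisfies
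\begin{equation}\label{e:bilip}
L^{-1}|s-t|-\omega\le D(\sigma(s),\sigma(t))\le L|s-t|+\omega .
\end{equation}
\end{corollary}
\begin{proof}
Apply Lemma \ref{l:compare} to $P_{0,1}$, use \eqref{e:circle}, and let $k\to\infty$ and then $\eta\to0$. Since $\tilde D(0,1)>0$, we get $\Delta\le3|\delta|$. By symmetry, $|\Delta|\le 3|\delta|$.

With $\eta=1$, the bound of the lemma now implies $\tilde D(z,w)\le C_1e^{C|\delta|k}|\pi|$. As $\tilde\gamma\to\gamma$, let $k\to\infty$ with $\delta k\to0$. The upper bound in \eqref{e:bilip} follows by exchanging the two metrics and using the continuity of $D$.

For the lower bound, apply the lemma to a $D$-geodesic between two given points of $\cB_2$. For large $R$, with high probability, all such geodesics lie in $B_R$. Two gaps of size at most $10e^{-k}$ remain. Apply the lemma with $2k$ to $D$-geodesics across them, then with $4k$ to the new gaps, and so on. By H\"older continuity of $D$, stage $i\ge1$ costs at most a fixed random multiple of $2^ie^{(C|\delta|-c)2^ik}$. The sum of these costs tends to $0$. By H\"older continuity of $\tilde D$, the total $\tilde D$-size of the gaps left after stage $i$ vanishes as $i\to\infty$. Thus $\tilde D\le 2C_1D+o(1)$ on $\cB_2\times\cB_2$, in probability.
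\end{proof}

\section{Every picture recurs along a geodesic}\label{s:recur}

Fix $\gamma$, distinct points $x,y$, and $\theta\in(0,1/2)$. Let $P=P_{x,y}$, and let $P^\circ$ be $P$ with a fraction $\theta$ of its length removed at each end. A compact set $N$ {\bf fits} $P$ if
\begin{itemize}
\item $P^\circ$ lies in the interior of $N$, while $x,y\notin N$, and
\item $x$ and $y$ are joined to infinity by disjoint arcs that meet $P\cup N$ only at $x$ and $y$.
\end{itemize}
By the Schoenflies theorem, all sufficiently small closed neighborhoods of $P^\circ$ fit $P$. In particular, some finite union of dyadic squares does.

A {\bf picture} in an open set consists of an arc in that set, a field on it modulo additive constants, and an assignment of lengths to paths in it modulo a constant factor. If $N$ fits $P$, then $(P^\circ,h,D)$ defines a picture in the interior of $N$. Let $\cA$ be a set of pictures in this interior. An arc $\tau\subset P$ is a {\bf copy} of $\cA$ of size $\lambda$ if some map $u\mapsto z+\lambda u$ pulls $(\tau,h,D)$ back to a member of $\cA$.

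\begin{proposition}[Recurrence]\label{p:recur}
Given $N$ and $p>0$, there are $\lambda,c,n_0>0$ such that the following holds for every $\cA$ with
\[
\PP\big(N\text{ fits }P\text{ and }(P^\circ,h,D)\in\cA\big)\ge p .
\]
Let $S_j$ be the supremum of $\sum|\tau|/|P|$ over families of disjoint copies of $\cA$ of size $\lambda e^{-j}$. Then $\sum_{j=1}^n\EE S_j\ge cn$ for all $n\ge n_0$.
\end{proposition}

It is essential that the constants do not depend on $\cA$, which may involve arbitrarily fine details of the field.

\subsection{Steering a geodesic through an arc}

Let $\bA=B_4\setminus\cB_1$. Fix a countable family of smooth functions with values in $[0,1]$ and compact support in $\bA$. We require that whenever $K\subset U\subset\bA$, with $K$ compact and $U$ open, some member equals $1$ near $K$ and is supported in $U$. Let $\cF$ be the countable set of functions $-M_1\phi_1-M_2\phi_2$, with $M_i\in\mathbb N$ and $\phi_i$ in this family.

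\begin{lemma}\label{l:steer}
Let $O$ be an open disc with closure in $B_3\setminus\cB_1$ that contains $x$, $y$ and $N$. Almost surely on the event that $D(x,y)<D(x,\partial O)$ and $N$ fits $P$, there is a finite set $\cF_0\subset\cF$ with the following property.

Let $\hat D$ be any proper length metric that induces the usual topology and gives paths in $\bA$ the same lengths as $D$. Suppose that a $\hat D$-geodesic between points $a,b\notin B_4$ meets $\cB_1$. Then there is $f\in\cF_0$, constant on $N$, such that every $e^{\xi f}\cdot\hat D$-geodesic from $a$ to $b$ contains $P^\circ$.
\end{lemma}

Whether a given $\cF_0$ has this property depends only on $h|_{\bA}$ modulo constants.

\begin{proof}
Let $u,v$ be points of $\partial B_3$ that are $\hat D$-nearest to $a,b$, at distances $d_a,d_b$. Put $c_0=D(\partial B_2,\partial B_3)$. By assumption, $\hat D(a,b)\ge d_a+d_b+2c_0$. Therefore
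\begin{equation}\label{e:far}
\hat D(u,b)\ge d_b+2c_0,\qquad \hat D(a,v)\ge d_a+2c_0,\qquad \hat D(u,v)\ge2c_0 .
\end{equation}
So $(u,v)$ lies in a compact set of pairs of distinct points that does not depend on $\hat D,a,b$. It suffices to fix distinct $u_0,v_0\in\partial B_3$ and find one $f$ that works whenever $(u,v)$ is close to $(u_0,v_0)$.

Since $N$ fits $P$, there are disjoint arcs $K_1$ from $u_0$ to $x$ and $K_2$ from $v_0$ to $y$ that meet $P\cup N$ only at $x$ and $y$. We take them in $B_3\setminus\cB_1$, apart from $u_0$ and $v_0$. Let $U_1,U_2,U$ be the closed $1/n$-neighborhoods of $K_1$, $K_2$ and $P\cup N$, and assume $(u,v)\in U_1\times U_2$. Each point of these neighborhoods can be joined to the corresponding set by a path in $\bA$ of length at most $\omega_n$, where $\omega_n\to0$. All error terms below are uniform over $\hat D,a,b$.

Choose $\phi_1$ equal to $1$ near $P\cup N$ and supported in $U$. Choose $\phi_2$ equal to $1$ near $K_1\cup K_2$ and supported in $U_1\cup U_2$. Choose $M_1$ so that $\eps_n=e^{-\xi M_1}$ satisfies $\eps_n\to0$ and $\omega_n/\eps_n\to0$. Let $f_n=-M_1\phi_1-M_2\phi_2$ and $D_n=e^{\xi f_n}\cdot\hat D$. The arcs $K_i$ have finite diameter in the internal metric of any open neighborhood. So for $M_2=M_2(n)$ large enough,
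\begin{equation}\label{e:cheap}
D_n(z,w)\le\eps_nD(x,y)+3\omega_n\qquad\text{for }z\in U_1,\ w\in U_2 .
\end{equation}
In particular, $D_n(a,b)\le d_a+d_b+o(1)$. For large $n$ we have $e^{\xi f_n}=\eps_n$ on $N$.

Let $\Gamma$ be a $D_n$-geodesic from $a$ to $b$. We claim that it meets $U_1$ and $U_2$ for large $n$. It meets $U_1\cup U\cup U_2$, since otherwise its length is at least $\hat D(a,b)$. It uses length at least $d_a-o(1)$ before its first visit. If it misses $U_2$, then its last visit is within $\omega_n$ of $K=K_1\cup P\cup N$. By \eqref{e:far}, the points of $K$ in a small fixed neighborhood of $u_0$ are at distance at least $d_b+c_0$ from $b$. The remaining points of $K$ are at positive distance from $\partial B_3$. So $\hat D(K,b)\ge d_b+c_1$, with $c_1>0$ uniform. This contradicts the bound on $D_n(a,b)$. The argument for $U_1$ is symmetric.

Thus $\Gamma$ has a subpath $\Gamma'$ that joins $U_1$ to $U_2$ and is otherwise outside both. On $\Gamma'$ we have $e^{\xi f_n}\ge\eps_n$. By \eqref{e:cheap}, its $\hat D$-length is at most $D(x,y)+o(1)$, and the $\hat D$-length it spends outside $U$ is $o(1)$. Since $K_1,K_2$ are disjoint and meet $P\cup N$ only at $x,y$, the endpoints of $\Gamma'$ tend to $x$ and $y$. Hence $\Gamma'\subset O$ for large $n$. By uniqueness of $P$, the paths $\Gamma'$ converge to $P$.

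Take an arc $P^+\subset P$ in the interior of $N$ that extends $P^\circ$ at both ends. Some subpaths $\Gamma''$ of $\Gamma'$ converge to $P^+$. The arc $P^+$ is the only geodesic between its endpoints. So for large $n$, both $\Gamma''$ and all $D$-geodesics between its endpoints lie in $N$, where $f_n$ is constant. As $\Gamma''$ minimizes $D_n$-length, it is a $D$-geodesic. By Theorem \ref{t:sc}, it contains $P^\circ$ for all large $n$. This holds along every sequence of choices of $\hat D,a,b,\Gamma$, so a single large $n$ works for all of them.
\end{proof}

\subsection{Proof of Proposition \ref{p:recur}}

Choose $R$ so that $x,y$ and $N$ lie in $B_R$ and $\PP(D(x,y)<D(x,\partial B_R))\ge1-p/2$. Intersect this event with the one in the hypothesis. The result is an event $E$ of probability at least $p/2$, determined by $h|_{B_R}$ modulo constants.

Fix a small $\eps>0$. Place $M$ small disjoint discs $z_i+\lambda B_R$ with closures in $B_3\setminus\cB_1$. By decoupling, if $M$ is large and then $\lambda$ is small, the rescaled event $E$ occurs in at least one disc with probability at least $1-\eps/2$. By Lemma \ref{l:steer}, there are a deterministic finite set $\cF_1\subset\cF$ and $c>0$, independent of $\cA$, such that the following hold with probability at least $1-\eps/2$.
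\begin{itemize}
\item In every disc where the hypothesis of Lemma \ref{l:steer} holds for the rescaled $x,y,N$, its conclusion holds with $\cF_1$.
\item In every such disc and for every $f\in\cF_1$, the $e^{\xi f}\cdot D$-length of the arc corresponding to $P^\circ$ is at least $cY$.
\item $\exp(-(h,f)_\nabla-\frac12\|f\|_\nabla^2)\ge c$ for every $f\in\cF_1$.
\end{itemize}
Call $(z,r)$ {\bf good} if $h^{z,r}$ has these properties and $E$ occurs in one of its discs. This has probability at least $1-\eps$ and depends only on $h^{z,r}|_\bA$ modulo constants.

Write $\nu=\mu_P/|P|$. Let $Z_{z,r}(h)$ be the supremum of $|\tau|/|P|$ over copies $\tau\subset B_{4r}(z)$ of size $\lambda r$, with value $0$ if there is none. Suppose that $(z,r)$ is good, $x,y\notin B_{4r}(z)$, and $\nu(B_r(z))>0$. The length of $P$ in $B_r(z)$ is at most that of any loop around this ball in $B_{3r}(z)$. Subtracting a nonnegative function from the field cannot increase $|P|$. So for some $f\in\cF_1$,
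\[
Z_{z,r}\big(h+f((\cdot-z)/r)\big)\ge c\,\nu(B_r(z)).
\]
The picture in the relevant disc is unchanged, because $f$ is constant on the rescaled $N$. Sum over $f\in\cF_1$ and apply the Cameron--Martin formula. Since the Dirichlet norm is scale invariant,
\begin{equation}\label{e:CM}
\EE\big[\nu(B_r(z));\ (z,r)\text{ good}\big]\le C\,\EE Z_{z,r}.
\end{equation}

Let $r_j=e^{-j}$. Averaging over translates of the lattice $8r_j\mathbb Z^2$ gives $r_j^{-2}\int Z_{z,r_j}\,dz\le CS_j$. For the left side of \eqref{e:CM}, fix $u\in B_{1/4}$. Goodness of $(w+ru,r)$ is determined by $h^{w,r}$ on $B_5\setminus\cB_{1/2}$. We take $\eps$ from Lemma \ref{l:annulus} for this annulus and $\eta=1/2$. Then with probability at least $1-Ce^{-n}$, at every point $w$ of the grid in $B_{R+1}$, the pair $(w+r_ju,r_j)$ is good for at least half of the $j\le n$. Apply this to the grid point nearest to a $\nu$-distributed point, and integrate over $u$. For large $n$ we get
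\[
\sum_{j=1}^nr_j^{-2}\int\EE\big[\nu(B_{r_j}(z));\ (z,r_j)\text{ good}\big]\,dz\ge cn .
\]
The centers within $4r_j$ of $x$ or $y$ contribute $o(n)$, as $\nu$ has no atoms. The proposition now follows from \eqref{e:CM}.\qed

\section{Additive functionals are multiples of length}\label{s:zeroone}

Consider measurable real functions $A_k(\sigma)=A_k(\sigma,h,D)$ of unoriented geodesics $\sigma$ with the following properties.
\begin{enumerate}
\item[(A1)] $A_k$ is additive when a geodesic is cut into two arcs, and $|A_k(\sigma)|\le|\sigma|$.
\item[(A2)] The ratio $A_k(\sigma)/|\sigma|$ depends only on the picture of $(\sigma,h,D)$ in the $\rho_k$-neighborhood of $\sigma$, where $\rho_k\to0$.
\item[(A3)] Translating the picture leaves this ratio unchanged. Dilating it by a fixed factor changes the ratio by $o(1)$ as $k\to\infty$, uniformly over pictures.
\end{enumerate}

\begin{theorem}[Zero-one law]\label{t:zeroone}
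There are deterministic numbers $m_k\in[-1,1]$ such that for every $R$,
\[
\sup_{\sigma\subset\cB_R}\big|A_k(\sigma)-m_k|\sigma|\big|\longrightarrow0\qquad\text{in probability.}
\]
The supremum is over all geodesics in $\cB_R$.
\end{theorem}

We need a classical square function estimate. An interval $I$ is {\bf $\eta$-bent} for a function $g$ if, somewhere on $I$, the function differs by at least $\eta|I|$ from the linear function with the same values at the endpoints. The {\bf class} of $I$ is the integer $i$ with $2^{-i-1}<|I|\le2^{-i}$.

\begin{lemma}\label{l:bent}
Let $g:[0,1]\to\mathbb R$ be $1$-Lipschitz. Consider a family of $\eta$-bent intervals in which at most $M$ members of each class contain any given point. Its total length is at most $C(\eta)M$.
\end{lemma}
\begin{proof}
Extend $g'$ by zero. Let $F_i$ be its convolution with a smooth compactly supported probability density rescaled to width $2^{-i}$. By Plancherel's theorem, $\sum_i\|F_{i+l}-F_{i-l}\|_2^2\le C(l)$. On an interval $I$ of class $i$, a primitive of $F_{i+l}$ is within $C2^{-l}|I|$ of $g$. Each primitive of $F_{i-l}$ is within $C2^{-l}|I|$ of a linear function there. So for large $l=l(\eta)$, every $\eta$-bent $I$ of class $i$ has $\int_I|F_{i+l}-F_{i-l}|^2\ge c\eta^2|I|$. Sum over the family.
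\end{proof}

\begin{proof}[Proof of Theorem \ref{t:zeroone}]
Fix $x\ne y$ and let $P=P_{x,y}$. Define the $1$-Lipschitz function $g_k(t)=A_k(P[0,t|P|])/|P|$ on $[0,1]$. We first show that $g_k$ is asymptotically linear in probability. If not, there are $\theta,\eta>0$ such that $[\theta,1-\theta]$ is $2\eta$-bent with probability bounded below along a subsequence.

Almost surely, one of countably many sets $N$ fits $P$. Passing to a further subsequence, we find a fixed $N$ and $p,c_1>0$ such that the following hold together with probability at least $p$.
\begin{itemize}
\item $N$ fits $P$ and contains the $\rho_k$-neighborhood of $P^\circ$.
\item $[\theta,1-\theta]$ is $2\eta$-bent for $g_k$.
\item Every arc of $P^\circ$ of length at least $|P^\circ|/6$ has diameter at least $c_1$.
\end{itemize}
Let $\cA_k$ be the set of pictures arising in this way, and apply Proposition \ref{p:recur}. Fix $n\ge n_0$. By (A2) and (A3), for large $k$, each copy of $\cA_k$ of size $\lambda e^{-j}$ with $j\le n$ corresponds to an $\eta$-bent interval for $g_k$.

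Take a family of disjoint copies for each $j\le n$. Suppose that two of the corresponding intervals have the same class and that their middle thirds meet. Then they share at least a sixth of the length of each. By the last condition above, their indices $j$ differ by at most a constant. Hence the intervals of each class have bounded overlap. Lemma \ref{l:bent} gives $\sum_{j\le n}S_j\le C$, with $C$ independent of $n$. For large $n$ this contradicts Proposition \ref{p:recur}.

Put $M_k(x,y)=A_k(P_{x,y})/|P_{x,y}|$. We have shown that $A_k(\tau)-M_k(x,y)|\tau|\to0$ in probability, uniformly over arcs $\tau\subset P_{x,y}$. Two geodesics from the same fixed point share an arc. It follows that $M_k(x,y)-M_k(x',y')\to0$ in probability for any two fixed pairs. By (A2), (A3) and decoupling, for large $|z|$ the pair $(M_k(0,1),M_k(z,z+1))$ is close in total variation to two independent copies of $M_k(0,1)$, uniformly in $k$. So the difference of two independent copies tends to $0$ in probability. Let $m_k$ be a median of $M_k(0,1)$.

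This proves the claim for the arcs of each rational geodesic. Lemma \ref{l:cover} and (A1) extend it to all geodesics in $\cB_R$.
\end{proof}

\section{An averaging argument over scales}\label{s:average}

The next proposition passes from geodesics at one scale to all roads at all scales. Its constants are uniform in $\gamma$, which will give the continuity in Theorem \ref{t:ergodic}.

\begin{proposition}\label{p:average}
For every $\eta>0$ there is $\eps=\eps(\eta,J)>0$ with the following property. Let $\gamma\in J$. Let $\Phi$ be an observable with $|\Phi|\le2$ that depends only on the field in $B_\eps$. Suppose that with probability at least $1-\eps$,
\begin{equation}\label{e:hyp}
\Big|\int\Phi(h(w+\cdot))\,\mu_\sigma(dw)\Big|\le\eps\qquad\text{for all geodesics }\sigma\subset\cB_2 .
\end{equation}
Then almost surely, for every road $\pi$ and $\mu_\pi$-almost every $z$,
\[
\limsup_{n\to\infty}\Big|\frac1n\sum_{j=1}^n\Phi(h(z+e^{-j}\,\cdot))\Big|\le11\eta .
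\]
\end{proposition}
\begin{proof}
\emph{The good events.} By Lemma \ref{l:annulus} and Proposition \ref{p:tight}, there is $C_0=C_0(\eta,J)\ge1$ such that the following holds almost surely, for every $R$ and all large $n$. At each point of $e^{-2n}\mathbb Z^2\cap B_R$, at most $\eta n$ scales $j\le n$ fail to be $C_0$-regular.

Let $L$ be a large integer, chosen below in terms of $C_0$ and $\eta$. Put $\rho=e^{-L}$ and $A=\cB_2\setminus B_\rho$. For $\ell,\zeta>0$, let $E$ be the event that
\begin{enumerate}
\item[(i)] $D(A,\partial B_{\rho/2}\cup\partial B_3)>\ell$, and
\item[(ii)] every road $\sigma\subset A$ of length at most $\ell$, whose endpoints are at distance at least $|\sigma|-\zeta$, satisfies $|\int\Phi(h(w+\cdot))\,\mu_\sigma(dw)|\le2\eps$.
\end{enumerate}
If $\eps<\rho/4$, then $E$ is determined by $h$ on $B_4\setminus\cB_{\rho/4}$. We make (i) likely, uniformly on $J$, by taking $\ell$ small. Then we choose $\eps$ small in terms of $\eta,C_0,L,\ell$. By Arzel\`a--Ascoli and the continuity of $w\mapsto\Phi(h(w+\cdot))$, the bound \eqref{e:hyp} implies (ii) for some random $\zeta>0$. So for a small deterministic $\zeta$, which may depend on $\Phi$ and $\gamma$, Lemma \ref{l:annulus} applies to $E$. Almost surely, for large $n$, the event $E$ fails at no more than $\eta n$ scales at each grid point.

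The rest of the proof is deterministic, given these events and Lemma \ref{l:square}.

\emph{The road near a typical point.} Fix a road $\pi$. Let $\mathcal D_j$ be the partition of its time interval into the maximal dyadic subintervals whose images have diameter at most $e^{-j}$. These partitions are nested. Let $t$ be an interior time satisfying \eqref{e:kir}, and put $z=\pi(t)$. Choose a closed interval $W$ with rational endpoints and with $t$ in its interior, so small that
\[
D(\pi(s),\pi(s'))\ge|s-s'|/2\qquad\text{for }s\le t\le s'\text{ in }W.
\]

Let $n$ be large, let $z_0$ be the grid point nearest to $z$, and write $s_j=s_{e^{-j}}(z_0)$. For a regular scale $j\in[\sqrt n,n]$, let $H_j$ be the convex hull of the times in $W$ at which $\pi$ is inside the loop of that scale. The endpoints of $W$ are mapped outside this loop, so the endpoints of $H_j$ are mapped onto it. Therefore
\begin{equation}\label{e:H}
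|H_j|\le2C_0s_j .
\end{equation}
Also, $\pi(s)\ne z$ for $s\in W\setminus\{t\}$, so $H_j$ shrinks to $t$ as $n\to\infty$.

Let $i\ge j+4$ be another regular scale. During $H_j\setminus H_i$ the road crosses the inner annulus of scale $j$, which takes length at least $s_j/C_0$. Hence
\begin{equation}\label{e:decay}
|H_i|\le\big(1-1/(2C_0^2)\big)|H_j| .
\end{equation}
Let $I\in\mathcal D_j$ contain $t$. Then $\pi(I)\subset B_{2e^{-j}}(z_0)$, and so $I\subset H_j$. During the dyadic parent of $I$, the road also crosses the inner annulus. Thus $|I|\ge s_j/(2C_0)$.

Call $j\in[\sqrt n,n-L]$ {\bf typical} if it is regular, at least half of $j+1,\dots,j+L$ are regular, and $h^{z_0,e^{-j}}\in E$. All but $4\eta n+o(n)$ of the scales $j\le n$ are typical. For typical $j$, consider the times in $I$ at which $\pi$ is in $B_{\rho e^{-j}}(z_0)$. Iterate \eqref{e:decay}. If $L$ was chosen large enough, these times lie in an interval of length at most $\eta|I|$.

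The rest of $I$ splits into at most $2+2C_0/\ell$ intervals of length at most $\ell s_j$. By \eqref{e:kir} and \eqref{e:H}, on each of them the length exceeds the distance between the endpoints by $o(s_j)$. So (ii) applies to each of them after rescaling. Write $X_j(s)=\Phi(h(\pi(s)+e^{-j}\,\cdot))$. For small $\eps$ we obtain
\begin{equation}\label{e:atom}
\Big|\frac1{|I|}\int_IX_j(s)\,ds\Big|\le2\eta+4C_0\eps\,(2+2C_0/\ell)\le3\eta .
\end{equation}

\emph{From intervals to points.} Let $\mathsf E_j$ denote conditional expectation given $\mathcal D_j$, for normalized Lebesgue measure on the time interval. By \eqref{e:atom}, for almost every $t$,
\[
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n|\mathsf E_jX_j(t)|\le3\eta+8\eta .
\]
Fix $l$. Along each residue class of $j$ modulo $l$, the variables $\mathsf E_{j+l}X_j-\mathsf E_jX_j$ are bounded martingale differences. Their averages therefore tend to $0$ for almost every $t$.

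Finally, translating a test function by $u$ changes it in $C^1$ by at most $C|u|$ times its $C^2$ norm. So for large $l$ and an annulus $A'$ depending only on $\Phi$,
\[
|X_j(t)-\mathsf E_{j+l}X_j(t)|\le C_\Phi\,e^{-l}\,\|h(z+e^{-j}\,\cdot)\|_{A',1}.
\]
Apply Lemma \ref{l:square} and let $l\to\infty$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

\subsection{The ergodic theorem}

\begin{proof}[Proof of Theorem \ref{t:ergodic}]
We may assume $|\Phi|\le1$. For integers $k\ge1$, put
\[
\Phi_k(g)=\frac1k\int_k^{2k}\Phi(g(e^{-t}\,\cdot))\,dt,\qquad A_k(\sigma)=\int\Phi_k(h(w+\cdot))\,\mu_\sigma(dw).
\]
These functionals satisfy (A1)--(A3), since a fixed dilation changes $\Phi_k$ by $O(1/k)$. By Theorem \ref{t:zeroone}, for each $\eta$ and all large $k$, Proposition \ref{p:average} applies to the observable $\Phi_k-m_k$. The average of $\Phi_k$ over the first $n$ integer scales differs by $O(k/n)$ from the average in Theorem \ref{t:ergodic} with $T=n$. So all limit points of the latter are within $11\eta$ of $m_k$. As $\eta$ is arbitrary, the numbers $m_k$ converge to some $m_\gamma(\Phi)$, and so do the averages.

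We now prove continuity at $\gamma$. Take $J$ with $\gamma$ in its interior, fix $\eta$, and let $\eps=\eps(\eta,J)$. Define
\[
\Psi_K(g)=\min_{k\in\{1,\dots,K\}}\Big|\frac1k\int_l^{l+k}\Phi(g(e^{-t}\,\cdot))\,dt-m_\gamma(\Phi)\Big|,
\]
with $l$ so large that this observable depends only on the field in $B_\eps$.

Take $L$ from Corollary \ref{c:compare}. Let $\mathcal K$ be the set of all $L$-bi-Lipschitz maps $\sigma:[0,T]\to(\cB_2,D)$, with $T\ge0$. It is compact for convergence of $T$ and uniform convergence of $\sigma(T\,\cdot)$. Its members are roads, and on each of them Lebesgue measure corresponds to a measure equivalent to length. By the first part, the continuous functions
\[
\sigma\longmapsto\int_0^T\Psi_K(h(\sigma(t)+\cdot))\,dt
\]
decrease to $0$ at every point of $\mathcal K$, almost surely. By Dini's theorem they do so uniformly. Fix $K$ such that their supremum is at most $\eps/2$ with probability at least $1-\eps/2$.

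Any limit of curves that satisfy \eqref{e:bilip} with $\omega\to0$ belongs to $\mathcal K$, and every such sequence has a convergent subsequence. So for $\tilde\gamma$ close to $\gamma$, the observable $\Psi_K$ satisfies \eqref{e:hyp} for the metric $\tilde D$ with probability at least $1-\eps$.

Apply Proposition \ref{p:average} with parameter $\tilde\gamma$, at a typical point of a $\tilde D$-geodesic. The scales $j$ at which $\Psi_K$ exceeds $\sqrt\eta$ have upper density at most $11\sqrt\eta$. For every other $j$ there is $k\le K$ such that the average of $\Phi$ over $[j+l,j+l+k]$ is within $\sqrt\eta$ of $m_\gamma(\Phi)$. Tile the scales from left to right by these intervals, using a unit interval at each exceptional $j$. This gives $|m_{\tilde\gamma}(\Phi)-m_\gamma(\Phi)|\le23\sqrt\eta$.
\end{proof}

The continuity argument used the theorem for general roads, and not only for geodesics.

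\subsection{Thickness and the derivative}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\phi$ be a smooth radial probability density supported in an annulus, and let $\psi(w)=\operatorname{div}(w\phi(w))$. Then $\int\psi=0$, and
\[
\frac d{dt}\big(h(z+e^{-t}\,\cdot),\phi\big)=\big(h(z+e^{-t}\,\cdot),\psi\big).
\]
By \eqref{e:circle}, almost surely $(h(z+e^{-t}\,\cdot),\phi)=h_{e^{-t}}(z)+o(t)$ for all $z$.

Let $\Phi^M(g)$ be the truncation of $(g,\psi)$ to $[-M,M]$. By Lemma \ref{l:square}, truncation changes the long-run averages over scales by at most $C/M$, at every $z$. The constant does not depend on $\gamma$. Hence $m_\gamma(\Phi^M)$ converges uniformly in $\gamma$ as $M\to\infty$. By Theorem \ref{t:ergodic}, its limit $\alpha=\alpha(\gamma)$ is continuous, and almost surely $\mu_\pi$-almost every point of every road $\pi$ has thickness $\alpha$. By \eqref{e:circle}, $|\alpha|\le2$.

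It remains to identify $\alpha$. We claim that
\begin{equation}\label{e:super}
G(\xi+\delta)-G(\xi)\le\alpha\delta+o(|\delta|)\qquad\text{as }\delta\to0 .
\end{equation}
Fix $\eta$ and $K$. Apply Lemma \ref{l:compare} to $P=P_{0,1}$ with $k=\lfloor K/|\delta|\rfloor$. By Proposition \ref{p:tight}, its left side is at least a fixed $c>0$ with probability at least $3/4$, for all small $\delta$. By \eqref{e:circle} and bounded convergence, almost surely,
\[
\int e^{\delta(h_{e^{-k}}(u)-\alpha k)}\,\mu_P(du)\longrightarrow|P|\qquad\text{as }\delta\to0 .
\]
Using $|\Delta|\le3|\delta|$, we get, for all sufficiently small $\delta$,
\[
(\Delta-\alpha\delta)\,k\le C'_\eta+13\sqrt\eta\,K,
\]
where $C_\eta'$ does not depend on $K$. Divide by $|\delta|k$. Let $\delta\to0$, then $K\to\infty$, and then $\eta\to0$. This proves \eqref{e:super}.

Both signs of $\delta$ are allowed in \eqref{e:super}, so $G'=\alpha$ wherever $G$ is differentiable. The function $G$ is Lipschitz and $\alpha$ is continuous. Hence $G$ is continuously differentiable, with $G'=\alpha$ everywhere. Then $Q=G/\xi$ satisfies
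\[
\frac{dQ}{d\xi}=\frac{\alpha-Q}{\xi}<0,
\]
because $\alpha\le2<Q$. By the inverse function theorem, $\xi$ is a continuously differentiable function of $Q$, and hence of $\gamma$. So is $d_\gamma=\gamma/\xi$. Finally,
\[
\frac{d_\gamma-\gamma d'_\gamma}{d_\gamma^2}=\frac{d\xi}{d\gamma}=\frac{\xi}{Q-\alpha}\cdot\frac{4-\gamma^2}{2\gamma^2}>0 .
\]
Substituting $d_\gamma^2=\gamma^2/\xi^2$ gives $\xi(Q-\alpha)=\kappa_\gamma$, that is, $\alpha=\alpha_\gamma$.
\end{proof}

\subsection{The dimension of length: the proof of Corollary \ref{c:dim}}

We use the notation from the proof of Proposition \ref{p:average}. Let $\mu_W$ be the length measure of $\pi|_W$. At a regular scale $j$, the crossing of the inner annulus and \eqref{e:H} give
\[
s_j/C_0\le\mu_W(B_{e^{-j}}(z))\le2C_0s_j .
\]
For almost every $t$, Theorem \ref{t:main} and \eqref{e:circle} give $s_j=e^{-\kappa_\gamma j+o(j)}$. Given a large integer $i$, take $n=2i$. There are regular scales on both sides of $i$ within distance $3\eta i$. Monotonicity in the radius, followed by $\eta\to0$, gives $\mu_W(B_r(z))=r^{\kappa_\gamma+o(1)}$.

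There are only countably many intervals $W$. For each of them, the Besicovitch differentiation theorem shows that $\mu_W(B_r(z))/\mu_\pi(B_r(z))$ has a positive limit at $\mu_W$-almost every $z$. The corollary follows.\qed

\subsection{Roads that avoid the geodesics}

Let $\cH$ be one-dimensional Hausdorff measure for $D$. The {\bf avoidance cost} of a geodesic $\sigma$ is
\[
A(\sigma)=\lim_{r\downarrow0}\ \inf_\pi\big(|\pi|-|\sigma|+\cH(\pi\cap\sigma)\big).
\]
The infimum is over roads that join the endpoints of $\sigma$ inside its $r$-neighborhood. By erasing loops, we may restrict it to simple roads.

\begin{lemma}\label{l:free}
Almost surely, $A(\sigma)=0$ for every geodesic $\sigma$.
\end{lemma}
\begin{proof}
Clearly $0\le A(\sigma)\le|\sigma|$. To check additivity, cut $\sigma$ at a point $z$ into $\sigma_1$ and $\sigma_2$. Competitors for the two arcs can be concatenated. The extra overlap vanishes in the limit, since the length of either arc within distance $r$ of the other tends to $0$. Conversely, take a simple competitor for $\sigma$. Keep its parts before the first visit and after the last visit to a small ball about $z$, and join both to $z$ by geodesics. As $r\to0$ and then the ball shrinks, these are competitors for $\sigma_1$ and $\sigma_2$ with vanishing extra cost.

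So the constant sequence $A_k=A$ satisfies (A1)--(A3). By Theorem \ref{t:zeroone}, there is a constant $m\in[0,1]$ such that almost surely $A(\sigma)=m|\sigma|$ for all $\sigma$. Suppose that $m>0$.

Let $P=P_{0,1}$ and $\theta=1/4$. A {\bf cheap detour} is a road $\beta$ that meets $P$ only at its two endpoints, with the following properties. The arc $\tau\subset P$ between these endpoints is within $D$-distance $|P|/100$ of the midpoint of $P$, and $0<|\beta|\le(1+m/2)|\tau|$. We claim that with positive probability, there is a cheap detour in the interior of a finite union of dyadic squares that fits $P$.

Take such a union $N$ that fits $P$. From a fixed countable family, choose a smooth function $0\le f\le1$ that is positive at the midpoint of $P$ and is supported in a very small ball $B$. Let $P_t$ be the geodesic from $0$ to $1$ for $h+tf$, where $t\in b\mathbb Z_{\ge0}$ and $e^{\xi b}=1+m/2$. These geodesics are almost surely unique, by absolute continuity.

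A path can go around $B$, so the length of $P_t$ is at most $|P|+o(1)$ as $B$ shrinks. Hence $P_t\to P$, uniformly in $t$. Remove a short fixed arc around the middle of $P_t$. For small $B$, the two remaining parts are $D$-geodesics, because they and all $D$-geodesics between their endpoints avoid $B$. By Theorem \ref{t:sc} and the uniqueness of $P$, all the $P_t$ therefore agree with $P$ outside an arbitrarily short arc around its midpoint. In particular, $N$ fits each of them.

The length of $P$ in the field $h+tf$ tends to infinity with $t$. So $P_{t+b}\ne P_t$ for some $t$. Let $\beta$ be an excursion of $P_{t+b}$ away from $P_t$, and let $\tau\subset P_t$ be the arc with the same endpoints. Writing $|\cdot|_t$ for length in $h+tf$, we have
\[
|\beta|_t\le|\beta|_{t+b}\le|\tau|_{t+b}\le(1+m/2)|\tau|_t .
\]
So $\beta$ is a cheap detour for $h+tf$. There are countably many choices of $(f,t,N)$, and the Cameron--Martin theorem proves the claim.

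Fix $N$ and $c>0$ such that, with positive probability, $N$ fits $P$ and its interior contains a cheap detour with $|\tau|\ge c|P^\circ|$. Apply Proposition \ref{p:recur} to the set of these pictures. Since $S_j\le1$, Fatou's lemma gives $\EE\limsup_jS_j>0$.

The detour in a copy cannot meet $P$ outside that copy, since it is shorter than the distance from its endpoints to the rest of $P$. Take the detours in a family of disjoint copies of size $\lambda e^{-j}$, and use nearly optimal competitors on the complementary arcs. Each arc $\tau$ now costs at most $m|\tau|/2$ in place of $m|\tau|$. The resulting roads lie in shrinking neighborhoods of $P$ as $j\to\infty$. Hence
\[
A(P)\le m|P|\Big(1-\frac c2\limsup_{j\to\infty}S_j\Big).
\]
This contradicts $A(P)=m|P|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:avoid}]
First let $x,y\in\mathbb Q^2$. Enumerate the rational geodesics, and let $F_i$ be the union of the first $i$. It is compact, and $\cH(F_i)<\infty$. A {\bf polygon} is a finite concatenation of rational geodesics. We construct polygons $\pi_i$ from $x$ to $y$ and open sets $V_i\supset F_i$ such that
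\begin{equation}\label{e:induct}
|\pi_i|<D(x,y)+\eps,\qquad \mu_{\pi_i}(\overline V_l)<2^{-l}\quad\text{for }1\le l\le i .
\end{equation}
If roads converge uniformly and their lengths converge, then their length measures converge weakly. So these strict inequalities survive sufficiently good approximations of this kind.

Start with $\pi_0=P_{x,y}$. Given $\pi_{i-1}$, replace each of its sides $\sigma$ by a simple road from Lemma \ref{l:free}, lying in the $r$-neighborhood of $\sigma$ and having cost at most $r$. As $r\to0$, this road converges to $\sigma$, together with its length. The length it spends in $F_i$ tends to $0$. Indeed, at most $r$ of it lies on $\sigma$, and the $\cH$-measure of the part of $F_i\setminus\sigma$ within $r$ of $\sigma$ tends to $0$. For small $r$, the new road therefore satisfies \eqref{e:induct} with a sufficiently small neighborhood $V_i$ of $F_i$. Let $\pi_i$ be a polygon that approximates it closely, with nearly the same length.

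Parametrize the $\pi_i$ at constant speed on $[0,1]$, and let $\pi$ be a subsequential uniform limit. It is Lipschitz with constant $D(x,y)+\eps$. Since $V_l$ is open, Fatou's lemma shows that $\pi$ spends time at most $2^{-l}/D(x,y)$ in $V_l$. The sets $F_l$ increase, so $\pi$ spends zero time in their union. By Lemma \ref{l:cover}, $\mu_\pi(\cG)=0$.

For arbitrary $x$ and $y$, choose sequences of rational points that converge rapidly to them. Concatenate the roads just constructed between successive points, with summable errors.
\end{proof}

\end{document}
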